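\documentclass[12pt,reqno]{amsart}
\usepackage{times,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}

\begin{document}

\title[Additivity violation with ten qubits]{Additivity violation of the minimum output entropy with ten qubits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The minimum output entropy of quantum channels has been known to be non-additive since the work of Hastings, but the counterexamples have been far too large to store or simulate. We show that additivity fails for a pair of channels from $10$ qubits to $6$ qubits, with ten Bell pairs as the joint input. The pair is built from $63$ Gaussian matrices, and a random sample works with probability above $0.99$. We also obtain a violation with output dimension $32$, a violation of more than $0.13$ nats with $12$ input qubits, and violations by channels arbitrarily close to the identity. The reduction in size comes from a different mechanism. Our channels usually do nothing, and each is paired with its transpose rather than its complex conjugate. On a maximally entangled input, an error in one channel can hardly be told from the same error in the other, which saves an amount of entropy of order one. Single inputs are controlled by a numerical radius estimate and a negative moment of a determinant.
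\end{abstract}

\maketitle

\section{Introduction}

Can an entangled input make two independent quantum channels less noisy than any product input does? In terms of the minimum output entropy (MOE), one asks for channels with
\begin{equation}\label{eq:violation}
H_{min}(\Phi_1\otimes\Phi_2)<H_{min}(\Phi_1)+H_{min}(\Phi_2).
\end{equation}
By a theorem of Shor \cite{Sh04}, such channels exist if and only if the Holevo capacity can be superadditive. Hastings \cite{Ha09}, building on Hayden and Winter \cite{HW08}, proved that they exist.

The size of the examples has been a problem ever since. Fukuda, King and Moser \cite{FKM10} made Hastings' proof quantitative, with about $3.9\times10^4$ Kraus operators acting in dimension about $7.8\times 10^{32}$. The argument was simplified in \cite{ASW11}. Belinschi, Collins and Nechita \cite{BCN16} brought the output dimension down to $183$, in a limit where the input dimension tends to infinity. Collins \cite{Co18} gave a proof based on the Haagerup inequality \cite{Haa79}. Collins and Youn \cite{CY22} extended that inequality to products of free groups and obtained a violation for the regularized MOE in an infinite dimensional commuting-operator setting, using more than $e^{18}$ Kraus operators.

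Much has been added recently. There are now deterministic examples \cite{LW26,ZZCW26a,SG26,CLW26}, unbounded violations \cite{Wa26,SG26,CLW26}, and violations for all R\'enyi orders \cite{LLNW26,ZZCW26b}. In the other direction, additivity is known for several classes of qubit channels \cite{Ki02,DSYAW26}. To our knowledge, however, no example of \eqref{eq:violation} has had an input of moderate size, or an output dimension substantially below $183$.

This paper gives examples that fit in the memory of a laptop. Logarithms are natural, and $\Omega_d$ is the maximally entangled state on $\C^d\otimes\C^d$.

\begin{theorem}\label{thm:main}
Let $(d,k,\delta)$ be one of the triples
\[
(1024,\ 64,\ 0.001),\qquad (8192,\ 32,\ 0.003),\qquad (4096,\ 128,\ 0.13).
\]
There are quantum channels $\Phi_1,\Phi_2:M_d(\C)\to M_k(\C)$ such that
\[
H\big((\Phi_1\otimes\Phi_2)(\Omega_d)\big)<H_{min}(\Phi_1)+H_{min}(\Phi_2)-\delta .
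\]
They are given by explicit formulas in $k-1$ independent complex Gaussian $d\times d$ matrices, and the inequality holds with probability greater than $0.99$.
\end{theorem}

As a consequence, entangled codewords beat product codewords for a channel whose input consists of $10$ qubits and $13$ classical bits and whose output consists of $6$ qubits (Corollary \ref{cor:holevo}). The same construction gives violations by channels arbitrarily close to the identity (Corollary \ref{cor:weak}).

Here is the idea. In the standard argument, a channel with $N$ Kraus operators of comparable weight is paired with its complex conjugate. A maximally entangled input then saves entropy of order $(\log N)/N$, which has to beat a single-channel loss of order $1/N$. The competition is between $\log N$ and a constant, so $N$ must be large. We use instead the channel
\[
\rho\longmapsto (1-q)\rho+q\sum_{a=1}^N L_a\rho L_a^*,
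\]
and we pair it with a channel whose operators are approximately the \emph{transposes} $L_a^T$. Applying $L_a$ to one half of $\Omega_d$ has the same effect as applying $L_a^T$ to the other half. So when exactly one error occurs, the output almost forgets on which side it occurred. This saves nearly $2q(1-q)\log 2$, whatever the value of $N$. The single-channel loss is of order $q\log(N/q)/N$. The competition is now between $N$ and $\log N$, and a few dozen operators suffice.

To keep $d$ small as well, we need estimates that are uniform in the input and have good constants. They play the role that the Haagerup inequality has in \cite{Co18,CY22}. The main one averages a negative power of a determinant over a spherical cap. It is a variant of the tube argument of \cite{Ha09,FKM10}, and is also in the spirit of the smoothing method for random quadratic forms used in \cite{Ol16}.

Section \ref{sec2} defines the channels. Section \ref{sec3} proves the uniform estimates and deduces a lower bound for the MOE. Section \ref{sec4} treats the entangled input and proves Theorem \ref{thm:main}. Section \ref{sec5} contains remarks and open questions.

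\section{Preliminaries}\label{sec2}

\subsection{Minimum output entropy}

We write $H(\rho)=-\tr\rho\log\rho$ for the von Neumann entropy, $h(t)=-t\log t-(1-t)\log(1-t)$ for the binary entropy, and $\norm{\cdot}_2$ for the unnormalized Hilbert--Schmidt norm. Inner products are linear in the second variable. For a channel $\Phi$,
\begin{gather*}
H_{min}(\Phi)=\min_{\|\psi\|=1}H(\Phi(\psi\psi^*)),\\
\chi(\Phi)=\sup_{(p_i,\rho_i)}\Big\{H\Big(\sum_ip_i\Phi(\rho_i)\Big)-\sum_ip_iH(\Phi(\rho_i))\Big\}.
\end{gather*}
By concavity, $H_{min}(\Phi)$ also bounds the output entropy of mixed inputs from below.

If $\Phi$ has Kraus operators $K_0,\dots,K_N$, its complementary channel is
\[
\Phi^c(\rho)=\big(\tr(K_i\rho K_j^*)\big)_{i,j=0}^N\in M_{N+1}(\C).
\]
On a pure input, $\Phi$ and $\Phi^c$ produce the same nonzero eigenvalues. The same holds for $\Phi\otimes\Psi$ and $\Phi^c\otimes\Psi^c$.

We use two standard inequalities. For states $\omega_i$ and a probability vector $p$,
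\begin{equation}\label{eq:mix}
H\Big(\sum_ip_i\omega_i\Big)\le -\sum_ip_i\log p_i+\sum_ip_iH(\omega_i).
\end{equation}
For positive matrices, the relative entropy $D(A\|B)=\tr A(\log A-\log B)$ is jointly convex and homogeneous. Hence
\begin{equation}\label{eq:subadd}
D(A_1+A_2\|B_1+B_2)\le D(A_1\|B_1)+D(A_2\|B_2).
\end{equation}

\subsection{The channels}\label{subsec:channels}

Let $N\ge2$. A tuple $L=(L_1,\dots,L_N)$ in $M_d(\C)$ is called \emph{isometric} if $\sum_aL_a^*L_a=\Id$. We identify a tuple with the $Nd\times d$ matrix obtained by stacking its entries. For $0<q<1$, put
\[
\Phi_{q,L}(\rho)=(1-q)\rho+q\sum_{a=1}^NL_a\rho L_a^*,\qquad H_q=h(q)+q\log N.
\]
The number $H_q$ is the entropy of the probability vector $(1-q,q/N,\dots,q/N)$.

For a state $\rho$, define the normalized Gram matrix
\[
\Gamma(\rho)=N\big(\tr(L_a\rho L_b^*)\big)_{a,b=1}^N.
\]
It is positive, has trace $N$, and is affine in $\rho$. Two quantities will control the MOE. With suprema over unit vectors, they are
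\[
c(L)=N\sup_\psi\sum_{a=1}^N|\la\psi,L_a\psi\ra|^2,\qquad
\Delta(L)=\sup_\psi\ \tr\big[\Gamma(\psi\psi^*)\log\Gamma(\psi\psi^*)\big].
\]
The first measures how much the vectors $L_a\psi$ can overlap with $\psi$. The second measures how far they can be from an orthogonal family of vectors of equal length.

Let $G=(G_1,\dots,G_N)$ be $d\times d$ matrices whose entries are independent complex Gaussians with $\E|g|^2=1$. Our two tuples are
\begin{equation}\label{eq:tuples}
L_a=G_a\Big(\sum_bG_b^*G_b\Big)^{-1/2},\qquad
L'_a=G_a^T\Big(\sum_b\overline{G_b}\,G_b^T\Big)^{-1/2}.
\end{equation}
They are the polar factors of the Gaussian tuples $(G_a)_a$ and $(G_a^T)_a$. Each is therefore a Haar distributed isometry $\C^d\to\C^N\otimes\C^d$. The channels of Theorem \ref{thm:main} will be
\[
\Phi_1=\Phi_{q,L}^c,\qquad \Phi_2=\Phi_{q,L'}^c,\qquad k=N+1.
\]

\subsection{Concentration}

We need two classical facts; see \cite[Sections 2.3 and 4.4]{AGZ10}. If $f$ is a $1$-Lipschitz real function of $G$ with respect to $\norm\cdot_2$, then
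\begin{equation}\label{eq:gauss}
\E e^{\lambda(f-\E f)}\le e^{\lambda^2/4}\quad(\lambda>0),\qquad
\mathbb P(f\ge\E f+\sqrt u)\le e^{-u}.
\end{equation}
The group $SU(n)$ with its Hilbert--Schmidt metric has Ricci curvature $n/2$. So if $f$ is $\ell$-Lipschitz on $SU(n)$, the Bakry--\'Emery criterion and Herbst's argument give, for the Haar measure,
\begin{equation}\label{eq:sun}
\mathbb P(f\ge\E f+t)\le\exp\big(-nt^2/(4\ell^2)\big).
\end{equation}

\section{Uniform estimates and the MOE}\label{sec3}

In Subsections \ref{subsec:radius} and \ref{subsec:det}, $L$ is the random tuple in \eqref{eq:tuples} and $u>0$ is a parameter. Every statement applies equally to $L'$, with $G_a^T$ in place of $G_a$.

\subsection{A numerical radius estimate}\label{subsec:radius}

Set
\begin{equation}\label{eq:xc}
x_0=\Big(\frac1{2\sqrt{N-1}}+\frac{\sqrt u}{d\sqrt N}\Big)^2,\qquad
c_0=\left(\frac{\sqrt2+\sqrt{N/d}+\sqrt{u/d}}{1-\frac1{8(N-1)}}\right)^2 .
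\end{equation}

\begin{lemma}\label{lem:polar}
We have $\E[G\mid L]=\mu\sqrt{Nd}\,L$ for a constant $\mu\ge1-\frac1{8(N-1)}$. Moreover, with probability at least $1-e^{-u}$,
\[
\big\|L-G/\sqrt{Nd}\big\|_2^2\le d\,x_0 .
\]
\end{lemma}

\begin{proof}
Let $S=(Nd)^{-1}\sum_aG_a^*G_a$, and let $y$ be a uniformly chosen eigenvalue of $S$. The standard moments of the complex Wishart law are
\[
\E y=1,\qquad \E y^2=1+\frac1N,\qquad \E y^{-1}=\frac N{N-1}.
\]
Since $(1+\sqrt y)^{-2}\le (4\sqrt y)^{-1}\le(1+y^{-1})/8$, we get
\begin{equation}\label{eq:sqrt}
\E(\sqrt y-1)^2\le\frac18\,\E\Big[(y-1)^2+\frac{(y-1)^2}y\Big]
=\frac18\Big(\frac1N+\frac1{N-1}\Big)\le\frac1{4(N-1)}.
\end{equation}
Now $G=\sqrt{Nd}\,LS^{1/2}$, where $L$ and $S$ are independent. By unitary invariance, $\E S^{1/2}=\mu\,\Id$ with
\[
\mu=\E\sqrt y=1-\tfrac12\E(\sqrt y-1)^2.
\]
This proves the first claim.

The quantity $\|L-G/\sqrt{Nd}\|_2=\|S^{1/2}-\Id\|_2$ is the distance from $G/\sqrt{Nd}$ to the set of isometries. It is thus $(Nd)^{-1/2}$-Lipschitz in $G$, and its mean is at most $\sqrt{d/(4(N-1))}$ by \eqref{eq:sqrt}. The second claim follows from \eqref{eq:gauss}.
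\end{proof}

\begin{proposition}\label{prop:c}
With probability at least $1-e^{-u}$, we have $c(L)\le c_0$.
\end{proposition}

\begin{proof}
For a tuple $A$, let $w(A)=\sup_\psi(\sum_a|\la\psi,A_a\psi\ra|^2)^{1/2}$. This is a norm, it is bounded by $\norm A_2$, and $c(L)=Nw(L)^2$.

For unit vectors $z\in\C^N$ and $\psi\in\C^d$, consider the Gaussian processes
\[
X_{z,\psi}=\operatorname{Re}\sum_a\overline{z_a}\la\psi,G_a\psi\ra,\qquad
Y_{z,\psi}=\operatorname{Re}\la z,g\ra+\sqrt2\operatorname{Re}\la\psi,g'\ra,
\]
where $g\in\C^N$ and $g'\in\C^d$ are independent standard complex Gaussian vectors. Their increments satisfy
\begin{align*}
\E(X_{z,\psi}-X_{z',\psi'})^2&=1-|\la\psi,\psi'\ra|^2\operatorname{Re}\la z,z'\ra\\
&\le(1-\operatorname{Re}\la z,z'\ra)+(1-|\la\psi,\psi'\ra|^2)\\
&\le(1-\operatorname{Re}\la z,z'\ra)+2(1-\operatorname{Re}\la\psi,\psi'\ra)\\
&=\E(Y_{z,\psi}-Y_{z',\psi'})^2.
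\end{align*}
The Sudakov--Fernique inequality gives
\[
\E w(G)=\E\sup X\le\E\sup Y\le\sqrt N+\sqrt{2d}.
\]
By Lemma \ref{lem:polar}, the conditional Jensen inequality and \eqref{eq:gauss},
\[
\E e^{\lambda\mu\sqrt{Nd}\,w(L)}\le\E e^{\lambda w(G)}\le e^{\lambda(\sqrt N+\sqrt{2d})+\lambda^2/4}.
\]
Take $\lambda=2\sqrt u$. By Markov's inequality,
\[
\mu\sqrt{Nd}\,w(L)\le\sqrt N+\sqrt{2d}+\sqrt u
\]
outside an event of probability at most $e^{-u}$.
\end{proof}

\subsection{A determinant estimate}\label{subsec:det}

We now bound $\Delta(L)$. Fix $0<s\le1/4$ and an integer $\beta$ with $1\le\beta<d-N$, and set
\begin{equation}\label{eq:epsB}
\begin{gathered}
\varepsilon=\frac{N+4\sqrt{Nu}}d,\\
B=\frac1\beta\Big[(d-1)\log\frac1s+\frac{N^2-1}2\log\frac{d-N}{d-N-\beta}+u\Big].
\end{gathered}
\end{equation}
The first step concerns the Gram matrix $\overline\Gamma=\Gamma(\Id/d)$ of the maximally mixed input.

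\begin{lemma}\label{lem:mean}
With probability at least $1-e^{-u}$, we have $\|\overline\Gamma-\Id\|_2\le\varepsilon$.
\end{lemma}

\begin{proof}
The matrix $P=LL^*$ is a Haar distributed projection of rank $d$ on $\C^N\otimes\C^d$, and $\overline\Gamma=\frac Nd(\mathrm{id}\otimes\tr)(P)$. Put $n=Nd$ and let $F$ be the flip on $\C^n\otimes\C^n$. By unitary invariance, $\E(P\otimes P)=a_1\Id+a_2F$. Taking traces against $\Id$ and $F$ gives
\[
a_1=\frac{d(dn-1)}{n(n^2-1)},\qquad a_2=\frac{d(n-d)}{n(n^2-1)}.
\]
Hence $\E\tr\overline\Gamma^2=\frac{N^2}{d^2}(a_1Nd^2+a_2N^2d)$. Since $\tr\overline\Gamma=N$,
\[
\E\|\overline\Gamma-\Id\|_2^2=\frac{N(N-1)(N^2-1)}{N^2d^2-1}\le\frac{N^2}{d^2}.
\]

Let $\mathbf L$ be the $N\times d^2$ matrix whose $a$-th row lists the entries of $L_a$. Then $\overline\Gamma=\frac Nd\mathbf L\mathbf L^*$ and $\|\mathbf L\|\le\|\mathbf L\|_2=\sqrt d$. So $\|\overline\Gamma-\Id\|_2$ is $(2N/\sqrt d)$-Lipschitz in $L$. As $d<n$, we may realize $L$ as the first $d$ columns of a Haar distributed element of $SU(n)$. Now apply \eqref{eq:sun} with $t=4\sqrt{Nu}/d$.
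\end{proof}

The next lemma is uniform in the input, and its proof uses no net.

\begin{lemma}\label{lem:det}
With probability at least $1-e^{-u}$, every unit vector $\psi$ satisfies
\[
-\log\det\big((1-s)\Gamma(\psi\psi^*)+s\overline\Gamma\big)\le B.
\]
\end{lemma}

\begin{proof}
Integrating against the uniform probability measure on the unit sphere of $\C^d$, define
\[
Z=\int\det\Gamma(\xi\xi^*)^{-\beta}\,d\xi .
\]

We first compute $\E Z$. For fixed $\xi$, the vector $L\xi$ is uniform on the unit sphere of $\C^N\otimes\C^d$. So $\Gamma(\xi\xi^*)$ has the law of $NW/\tr W$, where $W=VV^*$ and $V$ is a standard complex Gaussian $N\times d$ matrix. The trace $\tr W$ is a Gamma variable of shape $Nd$ and is independent of $W/\tr W$. By Gram--Schmidt, $\det W$ is a product of independent Gamma variables of shapes $d,d-1,\dots,d-N+1$. Therefore
\[
\E Z=\frac{\E(\det W)^{-\beta}}{N^{N\beta}\,\E(\tr W)^{-N\beta}}
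=\prod_{i=1}^\beta\prod_{j=0}^{N-1}\frac{d-i+j/N}{d-i-j}.
\]
Using $\log(1+t)\le t$ and $\sum_{j=0}^{N-1}(j+j/N)=(N^2-1)/2$, we obtain
\[
\log\E Z\le\frac{N^2-1}2\sum_{i=1}^\beta\frac1{d-N+1-i}
\le\frac{N^2-1}2\log\frac{d-N}{d-N-\beta}.
\]
By Markov's inequality, $Z\le e^u\,\E Z$ with probability at least $1-e^{-u}$.

Next we bound $Z$ from below in terms of an arbitrary unit vector $\psi$. The variable $1-|\la\psi,\xi\ra|^2$ has distribution function $t^{d-1}$ on $[0,1]$. Hence the cap
\[
\mathcal C=\{\xi:\ 1-|\la\psi,\xi\ra|^2\le s\}
\]
has measure $s^{d-1}$, and the mean of $1-|\la\psi,\xi\ra|^2$ on $\mathcal C$ is $s(d-1)/d$. The cap is invariant under the unitaries that preserve $\C\psi$. It follows that the mean of $\xi\xi^*$ on $\mathcal C$ is $(1-s)\psi\psi^*+s\,\Id/d$. The function $A\mapsto(\det A)^{-\beta}$ is convex on positive matrices and $\Gamma$ is affine, so Jensen's inequality gives
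\[
Z\ge s^{d-1}\det\big((1-s)\Gamma(\psi\psi^*)+s\overline\Gamma\big)^{-\beta}.
\]
Comparing the two bounds on $Z$ proves the lemma.
\end{proof}

To pass from determinants to entropies, we compare the nonnegative functions
\[
\iota(y)=y-1-\log y,\qquad \varphi(x)=x\log x-x+1.
\]

\begin{lemma}\label{lem:scalar}
Let $0<s\le1/4$ and $y(x)=s+(1-s)x$.
\begin{enumerate}
\item For $y\ge s$, we have $s^2(y^{-1}-1)^2\le\iota(y)$.
\item For $X>1$ and $0\le x\le X$, we have $\varphi(x)\le\dfrac{\varphi(X)}{\iota(y(X))}\,\iota(y(x))$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\iota(s)-(1-s)^2$ decreases on $(0,1/2)$ and is positive at $1/4$. Thus $\iota(s)\ge(1-s)^2$.

(1) The difference $\iota(y)-s^2(y^{-1}-1)^2$ has derivative $(1-y^{-1})(1-2s^2y^{-2})$. It increases on $[s,\sqrt2s]$ from a nonnegative value, decreases to $0$ on $[\sqrt2s,1]$, and increases afterwards.

(2) Put $j(x)=\iota(y(x))$ and $a=s/(1-s)$. Both $\varphi$ and $j$ vanish at $1$ together with their first derivatives, and
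\[
r(x):=\frac{\varphi''(x)}{j''(x)}=\frac{(x+a)^2}x .
\]
The function $r$ is convex, and $r(a^2)=r(1)=(1-s)^{-2}$. In particular $r$ increases on $[1,\infty)$. By the monotone form of l'H\^opital's rule, applied twice, $\varphi/j$ increases on $(1,\infty)$, starting from the limit $(1-s)^{-2}$. This settles the range $1\le x\le X$ and shows that $\varphi(X)/j(X)\ge(1-s)^{-2}$.

It remains to see that $f=j-(1-s)^2\varphi$ is nonnegative on $[0,1]$. On $[a^2,1]$ it is convex with $f(1)=f'(1)=0$, so it is nonnegative there. On $[0,a^2]$ it is concave, with $f(a^2)\ge0$ and $f(0)=\iota(s)-(1-s)^2\ge0$.
\end{proof}

\begin{proposition}\label{prop:Delta}
Suppose that $y_0>1$ satisfies
\begin{equation}\label{eq:y0}
\iota(y_0)-\varepsilon\sqrt{\iota(y_0)}\ge B,
\end{equation}
and put $X=(y_0-s)/(1-s)$. Then $\Delta(L)\le\varphi(X)$ with probability at least $1-2e^{-u}$.
\end{proposition}

\begin{proof}
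Assume the conclusions of Lemmas \ref{lem:mean} and \ref{lem:det}, and fix a unit vector $\psi$. Let $x_1,\dots,x_N$ be the eigenvalues of $\Gamma=\Gamma(\psi\psi^*)$. The matrix $A=(1-s)\Gamma+s\Id$ has eigenvalues $y_i=y(x_i)\ge s$ and trace $N$. Hence
\[
J:=-\log\det A=\sum_i\iota(y_i).
\]
The matrix $E=\overline\Gamma-\Id$ is traceless. Concavity of $\log\det$ and Lemma \ref{lem:scalar}(1) give
\begin{align*}
B\ge-\log\det(A+sE)&\ge J-s\tr\big((A^{-1}-\Id)E\big)\\
&\ge J-\varepsilon s\|A^{-1}-\Id\|_2\ge J-\varepsilon\sqrt J .
\end{align*}
The function $t-\varepsilon\sqrt t$ is strictly increasing where it is positive, and $B>0$. So \eqref{eq:y0} implies $J\le\iota(y_0)$. In particular $y_i\le y_0$, that is, $x_i\le X$, for every $i$. Since $\sum_ix_i=N$, Lemma \ref{lem:scalar}(2) yields
\[
\tr\Gamma\log\Gamma=\sum_i\varphi(x_i)\le\frac{\varphi(X)}{\iota(y_0)}\,J\le\varphi(X).\qedhere
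\]
\end{proof}

\subsection{The minimum output entropy of $\Phi_{q,L}$}

The following bound is deterministic. For $c>0$, write
\[
\kappa(c)=c\Big(1+\log\Big(1+\frac{N(1-q)}{qc}\Big)\Big).
\]

\begin{theorem}\label{thm:single}
Let $L$ be any isometric tuple, and let $c>0$ satisfy $c\ge c(L)$. Then
\[
H_{min}(\Phi_{q,L})\ge H_q-\frac qN\big(\Delta(L)+\kappa(c)\big).
\]
\end{theorem}

\begin{proof}
Fix a unit vector $\psi$. Put $\Gamma=\Gamma(\psi\psi^*)$ and $v=(\la\psi,L_a\psi\ra)_a\in\C^N$. The complementary output is
\[
\rho=\Phi^c_{q,L}(\psi\psi^*)=
\begin{pmatrix}1-q&\sqrt{q(1-q)}\,v^*\\ \sqrt{q(1-q)}\,v&\frac qN\Gamma\end{pmatrix}.
\]
Let $\mathcal P$ be the pinching that deletes the two off-diagonal blocks. Then
\[
H(\mathcal P\rho)=H_q-\frac qN\tr\Gamma\log\Gamma,\qquad
H(\mathcal P\rho)-H(\rho)=D(\rho\|\mathcal P\rho).
\]

The matrix $\Gamma/N-vv^*$ is positive, since it is a Gram matrix of the components of the vectors $L_a\psi$ orthogonal to $\psi$. Define
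\[
\zeta=(\sqrt{1-q},\sqrt q\,v),\qquad \Sigma=0\oplus q(\Gamma/N-vv^*).
\]
Then $\rho=\zeta\zeta^*+\Sigma$ and $\mathcal P\rho=\mathcal P(\zeta\zeta^*)+\Sigma$. With $\alpha=1-q$ and $b=q\|v\|^2$, inequality \eqref{eq:subadd} gives
\[
D(\rho\|\mathcal P\rho)\le D\big(\zeta\zeta^*\|\mathcal P(\zeta\zeta^*)\big)
=\alpha\log\Big(1+\frac b\alpha\Big)+b\log\Big(1+\frac\alpha b\Big).
\]
The right-hand side increases with $b$, and $b\le qc/N$. Evaluating at $b=qc/N$ and using $\alpha\log(1+b/\alpha)\le b$, we find $D(\rho\|\mathcal P\rho)\le\frac qN\kappa(c)$.
\end{proof}

\section{Additivity violation}\label{sec4}

We turn to the entangled input. The next bound is deterministic too.

\begin{proposition}\label{prop:joint}
Let $L,L'$ be isometric tuples, and put $x=\frac1{4d}\sum_a\|L_a-(L'_a)^T\|_2^2$. Then
\[
H\big((\Phi_{q,L}\otimes\Phi_{q,L'})(\Omega_d)\big)\le2H_q-2q(1-q)\big(\log2-h(x)\big).
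\]
\end{proposition}

\begin{proof}
Write $\Omega_d=\omega\omega^*$ with $\omega=d^{-1/2}\sum_ie_i\otimes e_i$, and put
\[
\ell_a=(L_a\otimes\Id)\omega,\qquad
r_a=(\Id\otimes L'_a)\omega=((L'_a)^T\otimes\Id)\omega .
\]
Grouping terms by the number of errors, the output is
\[
(1-q)^2\,\Omega_d+2q(1-q)\,\sigma_1+q^2\sigma_2 .
\]
Here $\sigma_2$ is a state of rank at most $N^2$, and
\[
\sigma_1=\frac12\sum_a(\ell_a\ell_a^*+r_ar_a^*)
=\sum_a\frac{(\ell_a+r_a)(\ell_a+r_a)^*}4+\sum_a\frac{(\ell_a-r_a)(\ell_a-r_a)^*}4.
\]
The last two sums have rank at most $N$ each, and their traces are $1-x$ and $x$. By \eqref{eq:mix}, $H(\sigma_1)\le\log N+h(x)$.

The probability vector $((1-q)^2,2q(1-q),q^2)$ has entropy $2h(q)-2q(1-q)\log2$. A second application of \eqref{eq:mix} bounds the output entropy by
\[
2h(q)-2q(1-q)\log2+2q(1-q)\big(\log N+h(x)\big)+2q^2\log N,
\]
which is the stated quantity.
\end{proof}

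\begin{theorem}\label{thm:general}
Let $N\ge2$, $0<q<1$, $u>0$, $0<s\le1/4$, and let $\beta$ be an integer with $1\le\beta<d-N$. Let $x_0,c_0,\varepsilon,B$ be at least as large as the values in \eqref{eq:xc} and \eqref{eq:epsB}, with $x_0\le1/2$. Let $y_0$ and $X$ be as in Proposition \ref{prop:Delta}, and define
\begin{gather*}
H_0=H_q-\frac qN\big(\varphi(X)+\kappa(c_0)\big),\\
m=N(1-q)\big(\log2-h(x_0)\big)-\kappa(c_0)-\varphi(X).
\end{gather*}
With probability at least $1-8e^{-u}$, the channels $\Phi_1=\Phi^c_{q,L}$ and $\Phi_2=\Phi^c_{q,L'}$ built from \eqref{eq:tuples} satisfy
\[
H_{min}(\Phi_i)\ge H_0\quad(i=1,2),\qquad
H\big((\Phi_1\otimes\Phi_2)(\Omega_d)\big)\le2H_0-\frac{2q}N\,m.
\]
\end{theorem}

\begin{proof}
Apply Lemma \ref{lem:polar} and Propositions \ref{prop:c} and \ref{prop:Delta} to both $L$ and $L'$. The total failure probability is at most $8e^{-u}$; no independence is needed. Theorem \ref{thm:single} gives the first inequality.

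By Lemma \ref{lem:polar}, both $(L_a)_a$ and $((L'_a)^T)_a$ lie within Hilbert--Schmidt distance $\sqrt{dx_0}$ of $G/\sqrt{Nd}$. So the number $x$ in Proposition \ref{prop:joint} is at most $x_0$, and $h(x)\le h(x_0)$. The input $\Omega_d$ is pure, so passing to complementary channels does not change its output entropy. This gives the second inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $u=7$, so that $8e^{-u}<0.0074$, and use the parameters in the table below. Each entry after the first block is one evaluation of an elementary formula. The second block lists upper bounds for the values in \eqref{eq:xc} and \eqref{eq:epsB}. The later blocks are computed from these rounded values.
\[
\renewcommand{\arraystretch}{1.15}
\begin{array}{lc|ccc}
d&=&1024&8192&4096\\
N=k-1&=&63&31&127\\
q&=&1/10&1/8&1/3\\
s&=&1/6&1/4&1/6\\
\beta&=&640&7900&2600\\
y_0&=&10&4.1&9.6\\ \hline
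x_0&&0.0041&0.0084&0.002\\
c_0&&3.06&2.29&2.67\\
\varepsilon&&0.144&0.011&0.061\\
B&&6.28&1.65&6.13\\ \hline
\iota(y_0)-\varepsilon\sqrt{\iota(y_0)}&\ge&6.32&1.67&6.18\\
X&=&11.8&77/15&11.32\\ \hline
N(1-q)(\log2-h(x_0))&\ge&37.79&17.48&57.46\\
\kappa(c_0)&\le&19.06&12.74&14.87\\
\varphi(X)&\le&18.33&4.27&17.15\\ \hline
m&\ge&0.40&0.47&25.44\\
2qm/N&\ge&0.0012&0.0037&0.133
\end{array}
\]
In each column \eqref{eq:y0} holds and $2qm/N>\delta$. Theorem \ref{thm:general} completes the proof.
\end{proof}

The standard reductions of Fukuda--Wolf \cite{FW07} and Shor \cite{Sh04} turn the pair into a single channel. We include the short argument to keep track of the dimensions.

\begin{corollary}\label{cor:holevo}
Let $(d,k,\delta)$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item There is a channel $\Theta_0:M_{2d}(\C)\to M_k(\C)$ such that
\[
H_{min}(\Theta_0\otimes\Theta_0)<2H_{min}(\Theta_0)-\delta .
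\]
\item There is a channel $\Theta$ with output $M_k(\C)$, whose input is $\C^d$ together with a classical register with $2k^2$ values, such that
\[
\chi(\Theta\otimes\Theta)>2\chi(\Theta)+\delta .
\]
In particular, the classical capacity of $\Theta$ exceeds its Holevo capacity.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\Theta_0$ measure an extra bit $i\in\{1,2\}$ and apply $\Phi_i$ to the rest of the input. Let $\Theta$ also read a label of one of the $k^2$ Weyl unitaries on $\C^k$ and conjugate the output by that unitary. By concavity, every output of either channel has entropy at least $H_0$. Hence $H_{min}(\Theta_0)\ge H_0$ and $\chi(\Theta)\le\log k-H_0$.

For two uses, set the bits to $1$ and $2$ and send $\Omega_d$. The output entropy is less than $2H_0-\delta$, which proves (1). For (2), choose the two Weyl labels independently and uniformly. The average output is maximally mixed, so $\chi(\Theta\otimes\Theta)>2\log k-2H_0+\delta$.
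\end{proof}

\begin{corollary}\label{cor:weak}
There is an absolute constant $C$ with the following property. For all $N\ge4$, $d\ge N^2$ and $0<q<1$, with probability greater than $0.99$,
\begin{multline*}
H_{min}(\Phi_{q,L})+H_{min}(\Phi_{q,L'})-H_{min}(\Phi_{q,L}\otimes\Phi_{q,L'})\\
\ge2q(1-q)\log2-Cq\,\frac{\log(N/q)}N.
\end{multline*}
Thus, for $q=1/2$ and $d=N^2$, the lower bound on the violation tends to half a bit as $N\to\infty$. For $0<q\le1/2$, additivity fails for channels within diamond distance $2q$ of the identity, with $O(\log\frac1q)$ Kraus operators in dimension $O(\log^2\frac1q)$.
\end{corollary}

\begin{proof}
In Theorem \ref{thm:general}, take $u=7$, $s=1/4$ and $\beta=\lfloor d/2\rfloor$. Since $d\ge4N$, we have $d-N-\beta\ge d/4$. So $c_0$, $\varepsilon$ and $B$ may be replaced by absolute constants, and then $y_0$ may be taken to be an absolute constant. We may also take $x_0=1/N$. It follows that
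\[
Nh(x_0)+\kappa(c_0)+\varphi(X)=O(\log(N/q)),
\]
which proves the inequality. For $q\le1/2$, its right-hand side is positive when $N$ is a large enough constant multiple of $\log(1/q)$. Finally, $\|\Phi_{q,L}-\mathrm{id}\|_\diamond\le2q$, and likewise for $L'$.
\end{proof}

\section{Concluding remarks}\label{sec5}

(1) The mechanism is easiest to see on the free group, in the setting of \cite{CY22}. Let $\sqrt NL_a$ and $\sqrt NL'_a$ be left and right multiplication by the generator $g_a$ on $\ell^2(\mathbb F_N)$. Both send $\delta_e$ to $\delta_{g_a}$, so the proof of Proposition \ref{prop:joint} applies to the composition of the two channels with input $\delta_e$ and $x=0$. The Haagerup inequality for words of lengths one and two gives $c(L)\le4$ and $\|\Gamma-\Id\|_2\le3$. Hence $\Delta(L)\le9$, because $\varphi(x)\le(x-1)^2$. The same bounds hold for $L'$. For $N=63$ and $q=1/10$ we have
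\[
N(1-q)\log2>39,\qquad 9+\kappa(4)<33.
\]
So the one-shot violation holds in that setting with $64$ Kraus operators.

(2) Our results concern the one-shot quantities $H_{min}$ and $\chi$. They show that regularization is already necessary for a channel from $11$ qubits to $6$ qubits. They do not decide whether the regularized MOE is additive for these channels. That would require a version of Theorem \ref{thm:single} for all tensor powers, as \cite{CY22} provides for its free group channels.

(3) The construction is random. A sample is easy to generate, and its two-use output entropy is that of a matrix of size $k^2$. We do not know an efficient way to certify the single-use bound for a given sample. By Theorem \ref{thm:single} and Proposition \ref{prop:joint}, a deterministic example would follow from any explicit tuple $L$ for which $L$ and $(L_a^T)_a$ are both isometric and both satisfy
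\[
\Delta+\kappa(c)<N(1-q)\log2 .
\]

(4) We do not expect the dimensions in Theorem \ref{thm:main} to be optimal. We bounded $c(L)$ and $\Delta(L)$ separately, although one input need not maximize both, and Proposition \ref{prop:Delta} allows the whole determinant bound to be spent on one eigenvalue. The smallest output dimension in which additivity fails is now at most $32$, and the smallest input dimension is at most $1024$. Their exact values remain open.

\end{document}
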